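\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{figure}{section}
\numberwithin{equation}{section}

\begin{document}

\title{Dotted matchings and integral Hodge classes on the Fermat varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Fermat varieties are a testing ground for the Hodge conjecture because they
contain many linear subspaces of middle dimension. Degtyarev and Shimada
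conjectured that the standard subspaces span a primitive sublattice of integral
homology. We prove this in every degree and every even dimension. The integral
Hodge conjecture follows for all Fermat varieties of prime degree or degree four,
and for those whose degree has no small prime factor. Our proof extends the
calculation by which Russell and Tymoczko embedded the homology of a two-row
Springer variety in that of a product of spheres. It also gives the integral Hodge
conjecture for all powers of certain curves with complex multiplication.
\end{abstract}

\section{Introduction}

Perfect matchings index two families of subvarieties that are usually studied
apart. Noncrossing matchings index the components of the Springer variety with
two equal Jordan blocks. Arbitrary matchings index the groups of standard linear
subspaces in the complex Fermat variety
\[X=\{z_1^m+\cdots+z_N^m=0\}\subseteq\PP^{N-1}\]
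of degree $m\geq3$ and even dimension $n=2d=N-2\geq 2$. Given a matching $J$ of
$\{1,\ldots,N\}$ and a root $\beta_{ij}$ of $\beta^m=-1$ for each arc, the
equations $z_j=\beta_{ij}z_i$ for $(i,j)\in J$ define a {\em standard subspace}
$\PP^d\subseteq X$. Let $L(X)\subseteq H_n(X,\Z)$ be the span of their classes.

In many degrees $L(X)$ has finite index in the lattice of Hodge classes, by work
of Ran, Shioda, and Aoki \cite{Ran,Sh,A}. This proves the rational Hodge
conjecture for those varieties but does not determine the index. The integral
question is different in kind, since Koll\'ar showed that the integral Hodge
conjecture can fail for hypersurfaces \cite{Ko}. For Fermat surfaces the question
goes back to Aoki--Shioda \cite{AS}. Sch\"utt--Shioda--van Luijk answered it for
$m\leq100$ \cite{SSL}, and Degtyarev answered it for all $m$ \cite{D}.

Degtyarev--Shimada conjectured that $L(X)$ is always {\em primitive}, meaning that
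$H_n(X,\Z)/L(X)$ is torsion-free \cite[Conjecture 1.2]{DS}. They reduced the
conjecture to commutative algebra and confirmed it by computer for finitely many
pairs $(n,m)$ with $4\leq n\leq8$. Aljovin--Movasati--Villaflor gave another
algorithm and verified the integral Hodge conjecture for the quartic and quintic
Fermat fourfolds \cite{AMV}.\footnote{These are the published cases known to us.
We also recall, too vaguely to cite, unrefereed computer-assisted announcements of
further cases. Nothing below relies on them.}

We settle the conjecture with an idea from the Springer side. Russell--Tymoczko
embed the Springer variety in $(S^2)^N$, using the antipodal map at one end of
each arc \cite{RT}. The homology class of a dotted matching becomes a product with
one factor $1$ or $y_i-y_j$ for each arc. The span of these products is stable
under the symmetric group, and they prove that the standard products are
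independent by finding distinct leading monomials. The leading coefficients are
$\pm1$, so their argument works modulo every prime. We observe that this is
exactly what primitivity requires for the Fermat cubic. For other degrees we
replace the sphere by $\PP^{\ell-1}$ and allow the arcs to cross.

There are four main results:
\begin{itemize}
\item over any field, dotted matchings span a subspace of $H_*((\PP^{\ell-1})^N)$
whose dimension is at least the number of balanced words of length $N$ in $\ell$
letters (Theorem \ref{leading terms});
\item the lattice $L(X)$ is primitive for all $m\geq3$ and all even $n\geq 2$
(Theorem \ref{main});
\item if $m$ is prime, or $m=4$, or all prime factors of $m$ exceed $n+2$, then
$X$ satisfies the integral Hodge conjecture, and standard subspaces generate its
middle Hodge lattice (Theorem \ref{IHC});
\item every power of a curve with nondegenerate complex multiplication by a
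maximal order satisfies the integral Hodge conjecture (Theorem \ref{curves}).
\end{itemize}
In the remaining degrees there are Hodge classes outside $L(X)\otimes\mathbb{Q}$,
and we make no claim about those classes.

We count leading monomials one vertex at a time. This is the recursion that
Garsia--Procesi used for the cohomology of Springer varieties \cite{GP}, in the
dual form of Bergeron--Garsia, who differentiate products of Vandermonde
determinants \cite{BG}. We add arcs to their determinants. When $\ell$ is odd,
which is the situation created by even $m$, determinants are not enough and we
need a family of Pfaffians as well. Lemma \ref{pfaffian} is the main new identity.
Spans of dotted permutations, a close relative of our spaces, occur in the
higher-level Schur--Weyl duality of Brundan--Kleshchev \cite{BK}; we do not use
that theory.

Sections \ref{lattice} through \ref{applications} need little beyond linear
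algebra and the classical results that we quote. The topology is collected in the
Appendix.

\section{The Fermat lattice $L(X)$}\label{lattice}

\subsection{Classical results about the homology of $X$}

Homology has integer coefficients, and we identify it with cohomology by
Poincar\'e duality. Let $h$ be the hyperplane class. We use two known facts.

\begin{proposition}\label{lefschetz} {\bf (Lefschetz)}
The group $H^{2j}(X)$ is generated by $h^j$ if $j<d$. If $d<j\leq n$ it is
generated by any linear subspace of codimension $j$ in $X$. The group $H^n(X)$ is
torsion-free.
\end{proposition}

The second is \cite[Theorem A]{A}, combined with the description of Hodge classes
by characters in \cite{Ran,Sh}.

\begin{proposition}\label{aoki} {\bf (Ran, Shioda, Aoki)}
Suppose that $m$ is prime, or $m=4$, or all prime factors of $m$ exceed $n+2$.
Then the rank of the lattice of Hodge classes in $H^n(X)$ is one more than the
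number of $N$-tuples of nontrivial $m^{th}$ roots of unity whose entries can be
split into mutually inverse pairs.
\end{proposition}

\subsection{The dotted matching construction}

In this paper a {\em matching} is a partition of $\{1,\ldots,N\}$ into pairs
$(i,j)$ with $i<j$. Crossings are allowed.

Let $R$ be $\Z$ or a field. Let $A$ be a commutative $R$-algebra that is free of
finite rank and has an $R$-algebra involution $a\mapsto\bar a$. Write
$A^*=\operatorname{Hom}_R(A,R)$.

\begin{definition}
The arc with label $\lambda\in A^*$ is the element of $A^*\otimes A^*$ given by
$a\otimes b\mapsto\lambda(a\bar b)$. A dotted matching is an element of
$(A^*)^{\otimes N}$ obtained by choosing a matching $J$ and placing an arc in
positions $i,j$ for each $(i,j)\in J$. The span of the dotted matchings is
$\LL_N(A)$.
\end{definition}

We set $\LL_0(A)=R$, and $\LL_N(A)=0$ if $N$ is odd. The arcs are exactly the
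tensors killed by $a\otimes1-1\otimes\bar a$ for all $a\in A$. Indeed a bilinear
form $B$ with this property satisfies $B(a,b)=B(a\bar b,1)$.

For even $N$ the module $\LL_N(A)$ is the image of the transpose of
\begin{equation}\label{rho}
\rho_N:A^{\otimes N}\to\bigoplus_JA^{\otimes N/2},\qquad
a_1\otimes\cdots\otimes a_N\mapsto\Big(\bigotimes_{(i,j)\in J}a_i\bar a_j\Big)_J.
\end{equation}
Over a field $\dim\LL_N(A)$ is thus the rank of $\rho_N$. Over $\Z$ the sublattice
$\LL_N(A)$ is primitive if and only if the rank of $\rho_N$ does not drop modulo
any prime.

The algebra that belongs to the Fermat variety is
\[A_m=\Z[t]/(1+t+\cdots+t^{m-1}),\qquad \bar t=t^{-1}.\]
The next proposition is a variant of the Degtyarev--Shimada criterion
\cite[Theorem 1.1]{DS}. The Appendix gives a direct proof.

\begin{proposition}\label{embedding}
There is a homomorphism $\gamma:H_n(X)\to(A_m^*)^{\otimes N}$ with kernel $\Z h^d$
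and with the following property. For each matching $J$, the span of the standard
subspaces with matching $J$ contains $h^d$, and $\gamma$ maps it onto the span of
the dotted matchings with underlying matching $J$.
\end{proposition}

\subsection{Balanced words}

Fix $\ell\geq1$ and let $r=\lfloor\ell/2\rfloor$. We use an alphabet of $\ell$
letters, namely $\pm1,\ldots,\pm r$ together with $0$ when $\ell$ is odd.

\begin{definition}
The weight of a word is the vector in $\Z^r$ whose $i^{th}$ entry is the number of
letters $i$ minus the number of letters $-i$. Its parity is the number of letters
$0$ modulo two. A word is balanced if its weight and parity are both zero. The
number of balanced words of length $N$ is $w_\ell(N)$.
\end{definition}

A word is balanced exactly when its positions can be matched so that matched
letters are negatives of each other. For example $w_2(N)=\binom{N}{N/2}$ for even
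$N$, and $w_3(4)=19$. The number of tuples in Proposition \ref{aoki} is
$w_{m-1}(N)$.

\begin{lemma}\label{reduced}
If $A=\C^\ell$ and the involution preserves at most one factor, then
$\dim\LL_N(A)=w_\ell(N)$.
\end{lemma}

\begin{proof}
Name the factors by letters so that the involution exchanges $i$ and $-i$. Let
$\delta_i\in A^*$ be the projection to factor $i$. The arc with label $\delta_i$
is $\delta_i\otimes\delta_{-i}$. Hence $\LL_N(A)$ is spanned by the basis tensors
that spell balanced words.
\end{proof}

\begin{lemma}\label{product}
Let $A=A'\times A''$ over a field, with both factors preserved by the involution.
Then
\[\dim\LL_N(A)=\sum_s\binom Ns\dim\LL_s(A')\,\dim\LL_{N-s}(A'').\]
If at most one of $\ell',\ell''$ is odd then
$w_{\ell'+\ell''}(N)=\sum_s\binom Nsw_{\ell'}(s)\,w_{\ell''}(N-s)$.
\end{lemma}

\begin{proof}
Decompose $(A^*)^{\otimes N}$ according to the set $I$ of positions that carry
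$(A')^*$. Each arc of $A$ is the sum of an arc of $A'$ and an arc of $A''$. So
$\LL_N(A)$ is the direct sum over $I$ of copies of
$\LL_{|I|}(A')\otimes\LL_{N-|I|}(A'')$. For the second formula, split the alphabet
into two alphabets of sizes $\ell'$ and $\ell''$ that are closed under negation.
\end{proof}

\section{Leading terms of dotted matchings}\label{core}

This section treats the most degenerate algebra that we need. Let $\Bbbk$ be any
field, possibly of characteristic two, and let
\[B_\ell=\Bbbk[x]/(x^\ell),\qquad \bar x=-x.\]
Our goal is the inequality $\dim\LL_N(B_\ell)\geq w_\ell(N)$.

\subsection{The antipodal model}

Write $1,y,\ldots,y^{\ell-1}$ for the basis of $B_\ell^*$ dual to
$1,x,\ldots,x^{\ell-1}$. Tensors in $(B_\ell^*)^{\otimes N}$ become polynomials in
$y_1,\ldots,y_N$. The arc with label $y^a$ in positions $i,j$ is
\[h_a(y_i,y_j)=\sum_{b=0}^ay_i^b(-y_j)^{a-b}\qquad(0\leq a<\ell).\]
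We define $h_a$ by this formula for every $a\geq0$, but call it an arc only when
$a<\ell$. Note that $h_a(y_j,y_i)=(-1)^ah_a(y_i,y_j)$.

Topologically $B_\ell^*$ is the homology of $\PP^{\ell-1}$, and $h_a$ is the class
of the graph of complex conjugation on $\PP^a$. When $\ell=2$ conjugation is
homotopic to the antipodal map of $S^2$. The arcs are then $1$ and $y_i-y_j$, and
dotted matchings are up to sign the line diagram sums of \cite{RT}.

Let $\partial_i$ be the operator that lowers the exponent of $y_i$ by one and
kills monomials not containing $y_i$. Then $\partial_ih_a(y_i,y_j)=h_{a-1}(y_i,y_j)$
and $\partial_jh_a(y_i,y_j)=-h_{a-1}(y_i,y_j)$, where $h_{-1}=0$. So
$\LL_N(B_\ell)$ is stable under each $\partial_i$.

\subsection{Determinants and Pfaffians}

All identities in this subsection are over $\Z$. Identify the exterior power
$\Lambda^s=\Lambda^s(\Z[y])$ with the alternating polynomials in $s$ variables.
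The product $F\wedge F'$ is then the signed sum of the products $FF'$ over all
ways to divide the variables between the two factors. Let
\[E_b=y^0\wedge y^1\wedge\cdots\wedge y^{b-1}\in\Lambda^b\]
be the Vandermonde determinant, with $E_0=1$. For odd $a$ the polynomial $h_a$ is
alternating, and
\[h_a=\sum_{b\text{ odd},\ b\leq a}y^b\wedge y^{a-b}.\]
Its divided power $h_a^{(k)}=h_a^{\wedge k}/k!$ is the Pfaffian of the matrix
$(h_a(y_i,y_j))$, and so has integer coefficients.

\begin{definition}
If $\ell=2r+1$ then for $0\leq c\leq r$ and $k\geq0$ let
\[P_{c,k}=E_{c+1}\wedge h_\ell^{(k)}\in\Lambda^{c+1+2k}.\]
We set $P_{c,-1}=0$.
\end{definition}

The polynomial $h_\ell$ is just outside the range of arcs.

We will single out the last variable and call it $z$. In the expression
$F\wedge h_a(\cdot,z)$ we treat $z$ as a scalar. Thus $F\wedge h_a(\cdot,z)$ is a
signed sum of products of $F$ with $h_a(y_i,z)$. We write $F\doteq z^jG$ if $G$
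does not involve $z$ and $F$ is $\pm z^jG$ plus terms of lower degree in $z$.

\begin{lemma}\label{identities}
For $0\leq b<\ell$ we have
\begin{align}
E_{b+1}&\doteq z^bE_b,\label{E-}\\
E_b\wedge h_{\ell-1}(\cdot,z)&\doteq z^{\ell-1-b}E_{b+1}.\label{E+}
\end{align}
If $\ell=2r+1$ then for all $k\geq0$ we also have
\begin{align}
P_{c,k+1}&\doteq z^{\ell-1-c}P_{c+1,k}&&(0\leq c<r),\label{P+}\\
\partial_zP_{c,k}+P_{c,k-1}\wedge h_{\ell-1}(\cdot,z)&\doteq z^{c-1}P_{c-1,k}
&&(1\leq c\leq r).\label{P-}
\end{align}
\end{lemma}

\begin{proof}
Equation \eqref{E-} is the expansion of a determinant along its last variable. In
\eqref{E+} the terms $y^a(-z)^{\ell-1-a}$ with $a<b$ are killed by $E_b$, and the
term with $a=b$ gives the right side.

Expansion along the last variable is a graded derivation of the exterior algebra,
acting from the right. It sends $y^a$ to $z^a$ and $h_\ell^{(k)}$ to
$h_\ell^{(k-1)}\wedge h_\ell(\cdot,z)$. Hence
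\begin{equation}\label{expand}
P_{c,k}=\sum_{a=0}^c\pm z^a\,E_{c+1}^{\hat a}\wedge h_\ell^{(k)}
\;+\;P_{c,k-1}\wedge h_\ell(\cdot,z),
\end{equation}
where $E_{c+1}^{\hat a}$ is $E_{c+1}$ with the factor $y^a$ omitted.

Use \eqref{expand} with $k+1$ in place of $k$. The last summand is
$\sum_{b>c}(-z)^{\ell-b}P_{c,k}\wedge y^b$, and $P_{c,k}\wedge y^{c+1}=P_{c+1,k}$.
The other summands have degree at most $c$ in $z$, and $c<\ell-1-c$ when $c<r$.
This proves \eqref{P+}.

Now apply $\partial_z$ to \eqref{expand}. The last summand becomes
$-P_{c,k-1}\wedge h_{\ell-1}(\cdot,z)$. The highest remaining term is
$\pm z^{c-1}E_c\wedge h_\ell^{(k)}=\pm z^{c-1}P_{c-1,k}$. This proves \eqref{P-}.
\end{proof}

The next lemma builds the Pfaffians out of genuine arcs.

\begin{lemma}\label{pfaffian}
Let $\ell=2r+1$, let $0\leq c\leq r$, and let $k\geq0$. There is a polynomial
$\Theta$ in $c+2k+2$ variables with $\Theta\doteq z^cP_{c,k}$ that is an integer
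combination of products of the following form: $E_c$ on $c$ of the variables,
times $k+1$ arcs that match the other variables.
\end{lemma}

\begin{proof}
Define generating functions
\[\eta(u)=\sum_{a\geq0}y^au^a,\qquad G(v)=\sum_{j\geq0}h_{2j+1}v^j,\]
with coefficients in $\Lambda^1$ and $\Lambda^2$ respectively. They satisfy
\[\frac{\eta(u)}{1+uz}=\sum_{a\geq0}h_a(\cdot,z)u^a,\qquad
2u\,G(u^2)=\eta(u)\wedge\eta(-u).\]
The second equation shows that $G(u^2)\wedge\eta(u)=0$ and $G(v)\wedge G(v)=0$.
Let
\[\Phi=E_c\wedge G(v_1)\wedge\cdots\wedge G(v_k)\wedge\eta(u).\]
Each coordinate of $\Phi$ in the monomial basis of $\Lambda^{c+2k+1}$ is a
polynomial in $u,v_1,\ldots,v_k$. It vanishes when $v_i=u^2$ and when $v_i=v_j$
for $i\neq j$. It is divisible by $u^c$, because $E_c\wedge y^a=0$ for $a<c$. It
is divisible by $v_i^c$, because every term of $h_{2j+1}$ with $j<c$ contains some
$y^a$ with $a<c$. Write
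\[v=v_1\cdots v_k,\qquad\Pi=\prod_i(u^2-v_i),\qquad\Delta=\prod_{i<j}(v_i-v_j).\]
The factors just found are pairwise coprime, so
\[\Phi=u^cv^c\,\Pi\,\Psi\qquad\text{with $\Psi$ divisible by $\Delta$.}\]

Divide with remainder in the variable $u^2$ to obtain
\[u^{2(r-c)}=Q\,\Pi+S.\]
Here $Q$ and $S$ have integer coefficients and are symmetric in $v_1,\ldots,v_k$,
and $S$ has degree less than $k$ in $u^2$. Since $S$ takes the value $v_i^{r-c}$
at $u^2=v_i$, Lagrange interpolation shows that $\Delta S$ lies in the ideal
$(v_1^{r-c},\ldots,v_k^{r-c})$. Therefore
\begin{equation}\label{congruence}
Q\,\Phi\equiv u^{2r-c}v^c\,\Psi\pmod{v_1^r,\ldots,v_k^r}.
\end{equation}
Using square brackets to extract a coefficient, define
\[\Theta=\frac1{k!}\,[v^{r-1}u^{2r}]\;\frac{Q\,\Phi}{1+uz}.\]

We first check that $\Theta$ has the required form. Only $h_1,h_3,\ldots,h_{2r-1}$
contribute from each $G(v_i)$, and only $h_a(\cdot,z)$ with $a\leq2r$ contributes
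from $\eta(u)/(1+uz)$. All of these are arcs. When the wedge product is expanded,
each collection of $k$ disjoint pairs of variables is assigned to
$G(v_1),\ldots,G(v_k)$ in $k!$ ways. These assignments have the same sign, and
they contribute equally because $Q$ is symmetric. So the factor $1/k!$ cancels.

Next we find the top term. By \eqref{congruence}
\[\Theta=\frac1{k!}\,[v^{r-1}u^c]\;\frac{v^c\,\Psi}{1+uz}.\]
This has degree at most $c$ in $z$. The coefficient of $z^c$ is
$\pm\frac1{k!}[v^{r-1}]\,v^c\Psi|_{u=0}$. On the other hand, computing $[u^c]\Phi$
in two ways gives
\[E_{c+1}\wedge G(v_1)\wedge\cdots\wedge G(v_k)=(-1)^kv^{c+1}\,\Psi|_{u=0}.\]
The coefficient of $v^r$ on the left is $E_{c+1}\wedge h_\ell^{\wedge k}=k!\,P_{c,k}$.
Hence $\Theta\doteq z^cP_{c,k}$.
\end{proof}

For example let $\ell=3$, $c=0$, and $k=1$. Then $Q=1$ and
\[\Theta=h_1\wedge h_2(\cdot,z)=(y^1\wedge y^0)\wedge(y^2-zy^1+z^2y^0)=-E_3=-P_{0,1}.\]

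\subsection{Removing a vertex}

Removing the last vertex of a matching leaves an unmatched vertex. The induction
therefore needs a larger family of spaces.

\begin{definition}
A state is a pair $\sigma=(\mu,\epsilon)$, where $\mu$ is a partition with at most
$r$ parts and $\epsilon\in\{0,1\}$. We require $\epsilon=0$ if $\ell$ is even. Let
$c$ be the number of parts of $\mu$. A generator of state $\sigma$ is a product of
the following polynomials, in disjoint sets of variables that together exhaust
$y_1,\ldots,y_N$:
\begin{itemize}
\item for the first column of $\mu$, the polynomial $E_c$ if $\epsilon=0$, and any
one of the polynomials $P_{c,k}$ if $\epsilon=1$ (even when $c=0$);
\item for each later column of $\mu$, the polynomial $E_b$ where $b$ is its height;
\item any number of arcs.
\end{itemize}
Let $\LL_N(\sigma)$ be the smallest subspace of $\Bbbk[y_1,\ldots,y_N]$ that
contains these generators and is stable under all $\partial_i$. Let $W_N(\sigma)$
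be the number of words of length $N$ with weight $\mu$ and parity $\epsilon$.
\end{definition}

In particular $\LL_N(\emptyset,0)=\LL_N(B_\ell)$ and $W_N(\emptyset,0)=w_\ell(N)$.

Permuting the entries of a weight, or changing their signs, does not change the
number of words. So if we sort words by their last letter we obtain
\begin{equation}\label{recursion}
W_N(\sigma)=\sum_{j=0}^{\ell-1}W_{N-1}(\sigma_j),
\end{equation}
where the states $\sigma_j$ are listed in Figure \ref{chart}. There $\mu\pm e_i$
means that $\mu_i$ is changed by one and the parts are sorted, and $\mu\cup(1)$
means that a new part $1$ is added.

\begin{figure}[h]
\begin{tabular}{|c||c|c|c|}
\hline
& Index $j$ & Last letter & State $\sigma_j$\\
\hline
{\bf Case 1} & $i-1$, for $1\leq i\leq c$ & $i$ & $(\mu-e_i,\epsilon)$\\
\hline
{\bf Case 2} & $\ell-i$, for $1\leq i\leq c$ & $-i$ & $(\mu+e_i,\epsilon)$\\
\hline
{\bf Case 3} & $c$, only if $\ell$ is odd & $0$ & $(\mu,1-\epsilon)$\\
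\hline
{\bf Case 4} & the other $2(r-c)$ indices & $\pm i$, for $i>c$ & $(\mu\cup(1),\epsilon)$\\
\hline
\end{tabular}
\caption{The states that follow $\sigma=(\mu,\epsilon)$.}\label{chart}
\end{figure}

\begin{theorem}\label{leading terms}
Over every field $\dim\LL_N(\sigma)\geq W_N(\sigma)$ for all $N$ and $\sigma$. In
particular $\dim\LL_N(B_\ell)\geq w_\ell(N)$.
\end{theorem}

\begin{proof}
We induct on $N$. When $N=0$ only the state $(\emptyset,0)$ has a word, and
$\LL_0(\emptyset,0)=\Bbbk$.

Let $N\geq1$ and put $z=y_N$. Let $T_j$ be the space of coefficients of $z^j$ in
those elements of $\LL_N(\sigma)$ that have degree at most $j$ in $z$. Filtering
by degree in $z$ gives $\dim\LL_N(\sigma)=\sum_j\dim T_j$. Each $T_j$ is stable
under $\partial_1,\ldots,\partial_{N-1}$, and applying $\partial_N$ shows that
$T_j\supseteq T_{j+1}$.

By \eqref{recursion} it is enough to prove $T_j\supseteq\LL_{N-1}(\sigma_j)$ for
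$0\leq j<\ell$. For this it is enough to find, for each generator $G$ of state
$\sigma_j$, an element $F\in\LL_N(\sigma)$ with $F\doteq z^{j'}G$ for some
$j'\geq j$.

The states $\sigma$ and $\sigma_j$ prescribe different factors for just one
column. We obtain $F$ from $G$ by replacing the factor for that column with a
polynomial in the same variables and $z$. The other factors are left alone. In
each case the replacement is a combination of factors that $\sigma$ allows for
that column, multiplied by arcs or acted on by $\partial_z$. Hence
$F\in\LL_N(\sigma)$.

\medskip
\noindent{\bf Case 1}: $j=i-1$ and $\sigma_j=(\mu-e_i,\epsilon)$.

Column $\mu_i$ of $\mu$ has height $b\geq i$ and loses one box. If $\epsilon=0$ or
$\mu_i\geq2$ then its factor in $G$ is $E_{b-1}$. Replace this by $E_b$. Equation
\eqref{E-} gives $j'=b-1\geq j$.

Otherwise $\epsilon=1$ and $b=c$, and the factor in $G$ is some $P_{c-1,k}$.
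Replace it by the left side of \eqref{P-}. Then $j'=c-1\geq j$.

\medskip
\noindent{\bf Case 2}: $j=\ell-i$ and $\sigma_j=(\mu+e_i,\epsilon)$.

Column $\mu_i+1$ of $\mu$ has height $b\leq i-1$, possibly zero, and gains one
box. It is not the first column, so its factor in $G$ is $E_{b+1}$. Replace this
by $E_b\wedge h_{\ell-1}(\cdot,z)$. Equation \eqref{E+} gives $j'=\ell-1-b\geq j$.

\medskip
\noindent{\bf Case 3}: $\ell$ is odd, $j=c$, and $\sigma_j=(\mu,1-\epsilon)$.

If $\epsilon=1$ then the factor for the first column in $G$ is $E_c$. Replace it
by $P_{c,0}=E_{c+1}$ and use \eqref{E-}. If $\epsilon=0$ then the factor is some
$P_{c,k}$. Replace it by the polynomial $\Theta$ of Lemma \ref{pfaffian}. In both
situations $j'=c$.

\medskip
\noindent{\bf Case 4}: $\sigma_j=(\mu\cup(1),\epsilon)$.

Here $c<r$, and $j\leq\ell-1-c$ because the larger indices belong to Case 2. If
$\epsilon=0$ then the factor for the first column in $G$ is $E_{c+1}$. Replace it
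by $E_c\wedge h_{\ell-1}(\cdot,z)$ and use \eqref{E+}. If $\epsilon=1$ then the
factor is some $P_{c+1,k}$. Replace it by $P_{c,k+1}$ and use \eqref{P+}. In both
situations $j'=\ell-1-c$.
\end{proof}

\section{The integral Hodge classes}\label{applications}

We now degenerate a general algebra to the algebras $B_\ell$. This gives a
criterion for primitivity, which we apply to Fermat varieties and then to curves.

\subsection{Antipodal algebras}

\begin{definition}
A finite-dimensional algebra with involution over an algebraically closed field
$\Bbbk$ is antipodal if
\begin{itemize}
\item it is a product of local algebras of the form $\Bbbk[x]/(x^e)$;
\item $\bar x\equiv-x \pmod{x^2}$ on each local factor that the involution preserves;
\item at most one of the preserved factors has odd dimension.
\end{itemize}
\end{definition}

\begin{lemma}\label{degeneration}
If $A$ is antipodal of dimension $\ell$ then $\dim\LL_N(A)\geq w_\ell(N)$.
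\end{lemma}

\begin{proof}
Group the local factors into orbits of the involution. At most one orbit has odd
total dimension. By Lemma \ref{product} we may assume that there is a single orbit.

Suppose $A$ is local. Filter it by powers of the maximal ideal. The associated
graded algebra with involution is $B_\ell$.

Suppose instead that the involution exchanges two local factors of dimension $e$.
Then $A$ is isomorphic to two copies of $\Bbbk[x]/(x^e)$ with the involution that
swaps them. The same is true of
\[\Bbbk[x]/\big(x^e(1-x)^e\big),\qquad\bar x=1-x,\]
in every characteristic. Identify $A$ with this algebra and filter it by degree in
$x$. The associated graded algebra with involution is $B_{2e}=B_\ell$.

In both situations the map $\rho_N$ of \eqref{rho} is filtered, and its associated
graded map is $\rho_N$ for $B_\ell$. The rank of a block triangular matrix is at
least the rank of its block diagonal part. Hence
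$\dim\LL_N(A)\geq\dim\LL_N(B_\ell)$, and Theorem \ref{leading terms} applies.
\end{proof}

\begin{proposition}\label{criterion}
Let $A$ be a ring with involution that is free of rank $\ell$ over $\Z$. Suppose
that $A\otimes\C$ is reduced and antipodal, and that $A\otimes\Fp$ is antipodal
for every prime $p$. Then $\LL_N(A)$ is a primitive sublattice of
$(A^*)^{\otimes N}$ of rank $w_\ell(N)$.
\end{proposition}

\begin{proof}
The rank of $\rho_N$ is $w_\ell(N)$ over $\C$ by Lemma \ref{reduced}. It is at
least $w_\ell(N)$ over each $\Fp$ by Lemma \ref{degeneration}.
\end{proof}

\subsection{The Hodge classes of $X$}

\begin{theorem}\label{main}
For every $m\geq3$ and every even $n\geq2$ the group $H_n(X)/L(X)$ is
torsion-free. The rank of $L(X)$ is $1+w_{m-1}(n+2)$.
\end{theorem}

\begin{proof}
Let $\Bbbk$ be $\C$ or $\Fp$. Let $q$ be the largest power of $p$ that divides
$m$, with $q=1$ when $\Bbbk=\C$. The polynomial $1+t+\cdots+t^{m-1}$ has the root
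$1$ with multiplicity $q-1$, and its other roots have multiplicity $q$. The local
factor of $A_m\otimes\Bbbk$ at a root $\zeta$ is generated by $x=t-\zeta$. It is
preserved by the involution only if $\zeta=\pm1$, and then
\[\bar x=t^{-1}-\zeta=-\zeta t^{-1}x\equiv-x\pmod{x^2}.\]
If the characteristic is not two then $q-1$ is even, so only the factor at $-1$
can be preserved and have odd dimension. In characteristic two there is at most
one preserved factor. Thus $A_m\otimes\Bbbk$ is antipodal, and it is reduced when
$\Bbbk=\C$.

By Proposition \ref{criterion} the lattice $\LL_N(A_m)$ is primitive of rank
$w_{m-1}(N)$. By Proposition \ref{embedding} we have $\gamma(L(X))=\LL_N(A_m)$ and
$\ker\gamma=\Z h^d\subseteq L(X)$. This gives the rank of $L(X)$. It also shows
that $H_n(X)/L(X)$ injects into the torsion-free group
$(A_m^*)^{\otimes N}/\LL_N(A_m)$.
\end{proof}

\begin{theorem}\label{IHC}
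Suppose that $m$ is prime, or $m=4$, or all prime factors of $m$ exceed $n+2$.
Then every Hodge class in $H^n(X,\Z)$ is an integer combination of standard
subspaces. The integral Hodge conjecture holds for $X$ in every codimension.
\end{theorem}

\begin{proof}
The lattice $L(X)$ consists of Hodge classes. It has finite index in the lattice
of all Hodge classes by Proposition \ref{aoki} and the rank in Theorem \ref{main}.
Since it is primitive the index is one. The other codimensions follow from
Proposition \ref{lefschetz}, because a standard subspace contains linear subspaces
of every smaller dimension.
\end{proof}

For cubics the Springer basis itself reappears. Following \cite{RT}, call a
noncrossing matching with some dotted arcs {\em standard} if no dotted arc is
nested below another arc. Let $1,y$ be the basis of $A_3^*$ dual to $1,t$. Give
each dotted arc the label $1$ and each undotted arc the label $y$.

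\begin{corollary}
The standard dotted noncrossing matchings form a $\Z$-basis of $\LL_N(A_3)$. The
standard subspaces with noncrossing matchings generate the Hodge classes in
$H^n(X,\Z)$ when $X$ is the Fermat cubic.
\end{corollary}

\begin{proof}
Since $\bar t=-1-t$, the arcs with labels $1$ and $y$ are $1-y_j+y_iy_j$ and
$y_i-y_j$. So the lowest-degree part of a standard dotted matching is its line
diagram sum, up to sign. By \cite[Sections 2.3 and 3.2]{RT} those with $k$
undotted arcs are in bijection with the standard tableaux of shape $(N-k,k)$, and
their line diagram sums have distinct leading monomials with coefficient $1$. Thus
the standard dotted matchings are independent modulo every prime. There are
$\binom N{N/2}=w_2(N)$ of them, so they form a basis of $\LL_N(A_3)$. The second
claim follows from Proposition \ref{embedding} and Theorem \ref{IHC}.
\end{proof}

\subsection{Powers of curves with complex multiplication}

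Let $C$ be a smooth projective complex curve of genus $g\geq1$. Suppose that the
ring of integers $\OO$ of a CM field $K$ of degree $2g$ acts on its Jacobian. The
complex multiplication is {\em nondegenerate} if the Hodge group is the whole
$g$-dimensional torus defined by $a\bar a=1$. For example $y^2=x^p-1$ has this
property for every odd prime $p$, with $\OO=\Z[e^{2\pi i/p}]$, by a theorem of
Kubota \cite{Ku}.

\begin{theorem}\label{curves}
If $C$ has nondegenerate complex multiplication by $\OO$ then every power of $C$
satisfies the integral Hodge conjecture in every codimension.
\end{theorem}

\begin{proof}
We first check the hypotheses of Proposition \ref{criterion} for $\OO$ with
complex conjugation. The algebra $\OO\otimes\C$ is reduced and has no preserved
factor. The local factors of $\OO\otimes\Fp$ are indexed by a prime $\mathfrak p$
over $p$ and an embedding $\OO/\mathfrak p\to\Fp$. Each has the form
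$\Fp[x]/(x^e)$, where $e$ is the ramification index of $\mathfrak p$ over $p$ and
$x$ is a uniformizer. A factor is preserved only if $\mathfrak p$ is ramified over
the real subfield $K^+$. In that situation $e$ is even, and
$x+\bar x\in\mathfrak p\cap K^+\subseteq\mathfrak p^2$. So $\LL_N(\OO)$ is
primitive of rank $w_{2g}(N)$.

Let $H=H^1(C,\Z)$. By the K\"unneth formula it suffices to show that the Hodge
classes in $H^{\otimes N}\subseteq H^N(C^N,\Z)$ are algebraic for each even $N$.
The space $H\otimes\C$ is a sum of $2g$ lines indexed by the embeddings of $K$. By
nondegeneracy the complex span of the Hodge classes is the sum of those tensor
products of lines in which each embedding occurs as often as its conjugate. Hence
the Hodge lattice in $H^{\otimes N}$ has rank $w_{2g}(N)$.

For $N=2$ the Hodge classes are therefore the tensors killed by all
$a\otimes1-1\otimes\bar a$. They are algebraic by the Lefschetz theorem on
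$(1,1)$-classes. Let $L\subseteq H^{\otimes N}$ be the span of products of these
classes over all matchings. Every element of $L$ is algebraic.

Both $H$ and $\OO^*$ are invertible $\OO$-modules, so they become isomorphic after
tensoring with $\Z_{(p)}$. Such an isomorphism identifies $L\otimes\Z_{(p)}$ with
$\LL_N(\OO)\otimes\Z_{(p)}$. This holds for every $p$, so $L$ is primitive of rank
$w_{2g}(N)$. It is thus the whole Hodge lattice.
\end{proof}

We expect a version of Theorem \ref{leading terms} for exterior powers, but we
have not proved one. It would give the following.

\begin{conjecture}
Let $Y$ be an abelian variety with nondegenerate complex multiplication by a
maximal order. For each $s$ the ring of integral Hodge classes on $Y^s$ is
generated by the divided powers of divisor classes.
\end{conjecture}

\section{Appendix}

We recall Pham's description of the Milnor fiber and use it to prove Proposition
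\ref{embedding}.

For $s\geq1$ let $F_s=z_1^m+\cdots+z_s^m$, let $S$ be the unit sphere in $\C^s$,
and define
\[Z_s=\{\operatorname{Re}F_s\geq0\}\subseteq\C^s,\qquad
M_s=\{F_s\in\R_{\geq0}\}\cap S,\qquad\Sigma_s=\{F_s=0\}\cap S.\]
The closed Milnor fiber $M_s$ is a compact oriented manifold of dimension $2s-2$
with boundary $\Sigma_s$ \cite{M}. The set $Z_s\cap S$ is also a manifold with
boundary. Multiplication by unit scalars identifies its interior with the product
of an open interval and the interior of $M_s$. So $M_s\subseteq Z_s\cap S$ is a
homotopy equivalence. Since $Z_s$ is a cone, its Borel--Moore homology satisfies
\[\HH_s:=H_s^{BM}(Z_s)\cong\widetilde H_{s-1}(M_s).\]

Let $\Gamma=\{z\in\C:z^m\in\R_{\geq0}\}$, a union of $m$ rays. The following is
proved in \cite{P}; see also \cite[Section 9]{M}.

\begin{proposition} {\bf (Pham)}
The inclusion $\Gamma^s\cap S\subseteq M_s$ is a homotopy equivalence.
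\end{proposition}

The space $\Gamma^s\cap S$ is the join of $s$ sets of $m$ points, so $M_s$ is
homotopy equivalent to a wedge of $(s-1)$-spheres. Moreover
\[\HH_s\cong H_s^{BM}(\Gamma^s)\cong\HH_1^{\otimes s}.\]
The closed inclusion $Z_s\times Z_{s'}\subseteq Z_{s+s'}$ defines a product
$\HH_s\otimes\HH_{s'}\to\HH_{s+s'}$. Restricting to
$\Gamma^s\times\Gamma^{s'}$ shows that this product concatenates tensors.
Similarly a permutation of the coordinates permutes the tensor factors, up to sign.

The group $\HH_1$ is the reduced homology of the set of $m^{th}$ roots of unity.
It is free of rank one over $A_m$, where $t$ acts by rotation through $2\pi/m$.
The module $A_m^*$ is also free of rank one, because $A_m$ is a quotient of
$\Z[t]$ by a monic polynomial. Fix an isomorphism $\HH_1\cong A_m^*$ of
$A_m$-modules.

\begin{lemma}\label{lines}
The fundamental classes of the $m$ lines in $\{F_2=0\}$ span the group of arcs in
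$\HH_2\cong A_m^*\otimes A_m^*$.
\end{lemma}

\begin{proof}
These classes correspond to the $m$ boundary circles of the connected oriented
surface $M_2$. So they span a primitive sublattice of $H_1(M_2)$ of rank $m-1$.
Scalar multiplication preserves each line and its orientation, so each class is
fixed by $t\otimes t$. Equivalently it is killed by $t\otimes1-1\otimes\bar t$,
which means that it is an arc. The group of arcs also has rank $m-1$, so the two
groups agree.
\end{proof}

\begin{proof}[Proof of Proposition \ref{embedding}]
The link $\Sigma_N$ is a circle bundle over $X$ with Euler class $\pm h$. Define
$\gamma$ to be the composition
\[H_n(X)\longrightarrow H_{N-1}(\Sigma_N)\longrightarrow H_{N-1}(M_N)
\cong\HH_N\cong(A_m^*)^{\otimes N},\]
where the first map comes from the Gysin sequence and the second from inclusion.

The kernel of the first map is $h\cap H_{n+2}(X)$, which is $\Z h^d$ by
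Proposition \ref{lefschetz}. The second map is injective because
$H_N(M_N,\Sigma_N)\cong H^{N-2}(M_N)=0$ for $N\geq4$. Hence $\ker\gamma=\Z h^d$.

Fix a matching $J$. Imposing the equations $z_j=\beta_{ij}z_i$ for all arcs but
one defines a linear space of codimension $d$ in $\PP^{N-1}$. It meets $X$ in $m$
standard subspaces with matching $J$, each with multiplicity one. Their sum is
$h^d$.

Finally, $\gamma$ sends a standard subspace to the fundamental class of its affine
cone in $Z_N$, up to sign. The cone is a product of lines, one in the plane of the
coordinates $z_i,z_j$ for each $(i,j)\in J$, and these lines can be chosen
independently. By Lemma \ref{lines} the classes of the cones span exactly the same
group as the dotted matchings with underlying matching $J$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMV} E. Aljovin, H. Movasati, and R. Villaflor Loyola, Integral Hodge
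conjecture for Fermat varieties, {\em J. Symbolic Comput.} 95 (2019).

\bibitem{A} N. Aoki, On some arithmetic problems related to the Hodge cycles on
the Fermat varieties, {\em Math. Ann.} 266 (1983).

\bibitem{AS} N. Aoki and T. Shioda, Generators of the N\'eron--Severi group of a
Fermat surface, in {\em Arithmetic and Geometry I}, Progr. Math. 35, 1983.

\bibitem{BG} N. Bergeron and A. Garsia, On certain spaces of harmonic polynomials,
{\em Contemp. Math.} 138 (1992).

\bibitem{BK} J. Brundan and A. Kleshchev, Schur--Weyl duality for higher levels,
{\em Selecta Math.} 14 (2008).

\bibitem{D} A. Degtyarev, Lines generate the Picard group of a Fermat surface,
{\em J. Number Theory} 147 (2015).

\bibitem{DS} A. Degtyarev and I. Shimada, On the topology of projective subspaces
in complex Fermat varieties, {\em J. Math. Soc. Japan} 68 (2016).

\bibitem{GP} A. Garsia and C. Procesi, On certain graded $S_n$-modules and the
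$q$-Kostka polynomials, {\em Adv. Math.} 94 (1992).

\bibitem{Ko} J. Koll\'ar, Trento examples, in {\em Classification of Irregular
Varieties}, Lecture Notes in Math. 1515, 1992.

\bibitem{Ku} T. Kubota, On the field extension by complex multiplication,
{\em Trans. Amer. Math. Soc.} 118 (1965).

\bibitem{M} J. Milnor, {\em Singular Points of Complex Hypersurfaces}, Ann. of
Math. Studies 61, 1968.

\bibitem{P} F. Pham, Formules de Picard--Lefschetz g\'en\'eralis\'ees et
ramification des int\'egrales, {\em Bull. Soc. Math. France} 93 (1965).

\bibitem{Ran} Z. Ran, Cycles on Fermat hypersurfaces, {\em Compositio Math.} 42
(1980).

\bibitem{RT} H. Russell and J. Tymoczko, Springer representations on the Khovanov
Springer varieties, arXiv:0811.0650.

\bibitem{SSL} M. Sch\"utt, T. Shioda, and R. van Luijk, Lines on Fermat surfaces,
{\em J. Number Theory} 130 (2010).

\bibitem{Sh} T. Shioda, The Hodge conjecture for Fermat varieties,
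{\em Math. Ann.} 245 (1979).

\end{thebibliography}

\end{document}
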